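\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\def\eps{\varepsilon}
\def\Diff{\operatorname{Diff}}
\def\D{\mathcal D}

\begin{document}

\title{Topological Invariance of Multipliers\\ for Generic Diffeomorphisms in the Newhouse Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a generic surface diffeomorphism in the Newhouse domain, dissipative or area-preserving, the multipliers of all saddles homoclinically related to a wild saddle are invariants of topological conjugacy. Moreover, any topological conjugacy with any $C^2$ diffeomorphism is smooth on the corresponding horseshoes. Such invariants were known for maps with a tangency between invariant manifolds of periodic points; generic maps have no such tangencies. The main tool is a comparison of the conjugacy at two saddles whose invariant manifolds come superexponentially close to a tangency. We also show that a conjugacy between $C^1$-generic area-preserving non-Anosov diffeomorphisms preserves the multipliers of all saddles.
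\end{abstract}

\section{Introduction}

\subsection{Moduli of tangencies}

In \cite{Pa} Palis discovered that a tangency of invariant manifolds makes eigenvalues visible to a topological conjugacy. Let $M$ be a closed connected surface. A \emph{saddle} of a diffeomorphism of $M$ is a periodic point $p$ whose \emph{multipliers}, that is, the eigenvalues of the derivative over the period, satisfy $|\lambda_p|<1<|\mu_p|$.

\begin{theorem}[Palis, \cite{Pa}]\label{thm:palis}
Let a homeomorphism $h$ conjugate two $C^2$ diffeomorphisms of $M$ and take saddles $p,q$ to saddles $\tilde p,\tilde q$. Suppose that $h$ takes a point of quadratic tangency of $W^u(q)$ and $W^s(p)$ to a point of quadratic tangency of $W^u(\tilde q)$ and $W^s(\tilde p)$. Then
\[
\frac{\ln|\lambda_q|}{\ln|\mu_p|}=\frac{\ln|\lambda_{\tilde q}|}{\ln|\mu_{\tilde p}|}.
\]
\end{theorem}

When this ratio is irrational, $h$ is given by power functions on a branch of $W^u(p)$ and a branch of $W^s(q)$ (de Melo \cite{dM}). If, in addition, the tangency is homoclinic, then both multipliers are invariants (Posthumus \cite{Po}). The $\Omega$-stable maps with finitely many moduli were studied in \cite{dMvS,GPS}. Gonchenko, Shilnikov and Turaev \cite{GST} proved that maps with infinitely many moduli are dense in the Newhouse domain.

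All these moduli are attached to tangencies between invariant manifolds of periodic points. By the Kupka--Smale theorem, such tangencies occur only for a meagre set of maps. Thus the works above leave the following question open: \emph{are the multipliers topological invariants of a generic diffeomorphism in the Newhouse domain?} We show that they are.

\subsection{Invariants of generic diffeomorphisms}

Let $\D^r$ denote either $\Diff^r(M)$ or the space $\Diff^r_\omega(M)$ of diffeomorphisms that preserve a smooth area form $\omega$.

\begin{definition}
A saddle $p_0$ of $f\in\D^r$ is \emph{wild} if every neighborhood of $f$ in $\D^r$ contains a map for which the continuation of $p_0$ has a homoclinic tangency. The \emph{Newhouse domain} is the interior of the set of maps that have a wild saddle.
\end{definition}

For $r\ge2$ the closure of this domain contains all maps with a homoclinic tangency, by the theorems of Newhouse \cite{N79} and, in the area-preserving case, of Duarte \cite{Du}. It also contains all area-preserving maps with an elliptic periodic point \cite{GT}.

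\begin{theorem}\label{thm:main}
For $2\le r\le\infty$ there is a residual set $\mathcal R\subset\D^r$ with the following property. Let $f\in\mathcal R$, let $g$ be any $C^2$ diffeomorphism of $M$, and let $h$ be a homeomorphism with $h\circ f=g\circ h$. Let $p$ be a saddle of $f$ homoclinically related to a wild saddle. Then
\begin{itemize}
\item[1)] $h(p)$ is a saddle of $g$ with the same multipliers as $p$;
\item[2)] the restrictions of $h$ to $W^u(p)$ and $W^s(p)$ are linear in the linearizing parametrizations. In particular, they are as smooth as $f$ and $g$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:horse}
In the setting of Theorem~\ref{thm:main}, let $\Lambda$ be a horseshoe of $f$ that contains $p$. Then $h(\Lambda)$ is a horseshoe of $g$, the map $h$ is a $C^2$ diffeomorphism on the stable and the unstable manifold of every point of $\Lambda$, and $h|_\Lambda$ extends to a $C^1$ diffeomorphism between neighborhoods of $\Lambda$ and $h(\Lambda)$.
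\end{theorem}

\begin{remark}
The map $g$ need not be generic, close to $f$, or area-preserving. The hyperbolicity of $h(p)$ and $h(\Lambda)$ is a part of the conclusion.

The unstable multipliers of finitely many orbits can be varied independently, so Theorem~\ref{thm:main} provides infinitely many independent moduli. By Theorem~\ref{thm:horse}, the Hausdorff dimension of $\Lambda$ and the Lyapunov exponents of all invariant measures on $\Lambda$ are topological invariants too. The theorems do not extend to all periodic points: the multipliers of a sink can be changed without leaving the conjugacy class.
\end{remark}

For area-preserving maps in the $C^1$ topology we get a dichotomy. An Anosov map is structurally stable, so its multipliers are not invariants. Generically, this is the only exception.

\begin{theorem}\label{thm:C1}
There is a residual set $\mathcal R^1\subset\Diff^1_\omega(M)$ such that if $f,g\in\mathcal R^1$ and $f$ is not Anosov, then every topological conjugacy between $f$ and $g$ takes each saddle to a saddle with the same multipliers.
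\end{theorem}

Genericity is understood here in the sense of Baire, and we make no claim about Lebesgue typical parameters in families. Our residual sets are defined by a condition of Liouville type. The technique of using such a condition to turn the characteristic numbers of saddles into topological invariants appears in the work of Ilyashenko, Minkov and Shilin \cite{IMS} on three-parameter families of planar vector fields.

\subsection{Contacts of invariant manifolds}

A \emph{defining function} of a local invariant manifold of a saddle is a function near the saddle that has nonzero differential and whose zero set is this manifold. We take it of class $C^1$ for $C^1$ maps, and of class $C^2$ for $C^2$ maps. Let $p,q$ be saddles of $f$, possibly equal, and let $\xi$, $\eta$ be defining functions of $W^s_{\rm loc}(p)$, $W^u_{\rm loc}(q)$.

\begin{definition}
An \emph{$N$-contact from $q$ to $p$} consists of an integer $k\ge1$, numbers $c,\delta>0$, a closed topological disc $R$, an arc $I\subset R$, and a choice of signs in the functions
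\[
x=\pm\,\xi\circ f^k,\qquad y=\pm\,\eta,
\]
such that these functions are defined near $R$ and the following holds.
\begin{itemize}
\item[(C0)] $R$ and $f^k(R)$ lie in the open $1/N$-neighborhoods of $q$ and $p$ respectively, and $\ln(1/\delta)>N(k+|\ln c|)$.
\item[(C1)] $\max(|x|,|y|)>\delta^{1/N}$ on $\partial R$.
\item[(C2)] $x<cy+\frac cN|y|+\delta^N$ on $R$.
\item[(C3)] $x>cy-\frac cN|y|-\delta^N$ on $I$. Moreover, $y<0$ at one end of $I$ and $y>\delta^{1/N}$ at the other.
\end{itemize}
The pair $(q,p)$ is \emph{Liouvillian} if, for some fixed $\xi$ and $\eta$, there is an $N$-contact from $q$ to $p$ for every $N$.
\end{definition}

The model is $x=cy-s^2+\epsilon$ in coordinates $(s,y)$, with $|\epsilon|<\delta^N$. At the scale $\delta$ it cannot be distinguished from a tangency, and this scale is superexponentially small with respect to the transition time $k$. Unlike a tangency, an $N$-contact persists under small perturbations.

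Suppose that $h$ conjugates $f$ to $g$ and that $\tilde p=h(p)$, $\tilde q=h(q)$ are saddles. Put
\[
a(p)=\frac{\ln|\mu_{\tilde p}|}{\ln|\mu_p|},\qquad b(q)=\frac{\ln|\lambda_{\tilde q}|}{\ln|\lambda_q|}.
\]
If the maps are $C^2$, let $\alpha_p,\beta_q\colon\mathbb R\to\mathbb R$ be the restrictions of $h$ to $W^u(p)$ and $W^s(q)$, written in the linearizing parametrizations. The following lemma extends the results of Palis and de Melo from tangencies to contacts.

\begin{lemma}\label{lem:comp}
Let $f,g$ be $C^1$ diffeomorphisms, let $(q,p)$ be a Liouvillian pair of $f$, and let $\tilde p,\tilde q$ be saddles of $g$. Then
\begin{itemize}
\item[1)] $a(p)\ge b(q)$.
\end{itemize}
If $f$ and $g$ are $C^2$, then moreover
\begin{itemize}
\item[2)] $a(p)=b(q)$;
\item[3)] if $\ln|\lambda_q|/\ln|\mu_p|$ is irrational, then each of $\alpha_p,\beta_q$ has the form $t\mapsto\mathrm{const}\cdot|t|^{a(p)}$ on at least one of the half-lines $t>0$, $t<0$.
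\end{itemize}
\end{lemma}

The difficulty is that we know neither the shape of the invariant manifolds of $g$ nor the modulus of continuity of $h$. Condition (C1) makes up for the latter. The former is replaced by a convexity argument.

\subsection{Definitions and known results}\label{sec:known}

Two saddles are \emph{(homoclinically) related} if the unstable manifold of the orbit of each one has a transverse intersection with the stable manifold of the orbit of the other. This is an equivalence relation, and it persists under perturbations. A \emph{horseshoe} is a transitive locally maximal hyperbolic set homeomorphic to the Cantor set. Any two of its periodic points are related.

The unstable manifold of a saddle of a $C^r$ map, $r\ge2$, has a $C^r$ \emph{linearizing parametrization} $\phi\colon\mathbb R\to W^u(p)$, unique up to scaling, in which the return map is $t\mapsto\mu_pt$. The same holds for $W^s(p)$.

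We freely use the inclination lemma, the local product structure, shadowing and bounded distortion, see \cite{KH}. We also need the following results.

\begin{itemize}
\item[(H)] A $C^2$ surface diffeomorphism is $C^1$-conjugate to its linear part near a fixed saddle \cite{Ha}.
\item[(K)] Let $\nu$ be an ergodic measure of a $C^2$ surface diffeomorphism with one positive and one negative Lyapunov exponent, and let $U$ be a neighborhood of its support. Then $\nu$ is a weak limit of measures carried by saddle orbits in $U$ whose exponents converge to those of $\nu$. An ergodic measure of positive entropy always has such exponents, and in this case $U$ contains a horseshoe. See \cite{Ka}, the supplement to \cite{KH}, and \cite{ACW}.
\item[(S)] For a subadditive sequence of continuous functions $\varphi_n$ over a continuous map of a compact metric space, $\lim\frac1n\max\varphi_n=\sup_\nu\inf_n\frac1n\int\varphi_n\,d\nu$, where $\nu$ runs over the ergodic measures \cite{Sch}.
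\item[(D)] If the ratio of the two singular values of $Dg^n$ grows exponentially, uniformly on a compact invariant set, then this set has a dominated splitting \cite{BG}.
\item[(G)] For a generic $f\in\Diff^1_\omega(M)$, every periodic point is either a saddle or an elliptic point whose multipliers are not roots of unity \cite{Ro}, and any two saddles are related \cite{BC,AC}. If $f$ is not Anosov, then it has an elliptic point and a wild saddle \cite{N77,BCF2}, and its topological entropy equals the supremum of the positive Lyapunov exponents of its saddles \cite{CT,BCF1}.
\end{itemize}

\section{The conjugacy near a saddle}\label{sec:local}

\subsection{Preliminary remarks}

Everywhere below $h\circ f=g\circ h$, and the tilde marks objects that belong to $g$. The points $p$ and $\tilde p=h(p)$ have the same period. If both are saddles, their multipliers have the same signs, because the sign tells whether the two branches of the invariant manifold are interchanged.

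In this section we consider one saddle $p$. We pass to an iterate, so that $p$ is fixed and has positive multipliers $\lambda<1<\mu$, and we write $a=a(p)$, $\alpha=\alpha_p$. Every statement has a counterpart obtained by reversing the time.

We have $\alpha(\mu t)=\tilde\mu\,\alpha(t)$. Hence, if $\alpha$ is increasing,
\begin{equation}\label{eq:P}
\alpha(t)=t^aP(\ln t),\qquad t>0,
\end{equation}
where $P$ is continuous, positive and $\ln\mu$-periodic. Similar formulas hold for $t<0$ and for $\alpha^{-1}$. It follows that, uniformly in $t\neq0$,
\begin{equation}\label{eq:slow}
\alpha(t')/\alpha(t)\to1\quad\Longleftrightarrow\quad t'/t\to1 .
\end{equation}

\subsection{The distance to the stable manifold}

Let $\tilde p$ be a saddle, and let $\xi,\tilde\xi$ be defining functions of $W^s_{\rm loc}(p)$ and $W^s_{\rm loc}(\tilde p)$. The map $h$ takes the germ of the first curve to the germ of the second. So we can choose the sign of $\tilde\xi$ in such a way that $\xi$ and $\tilde\xi\circ h$ have the same sign near $p$. In the $C^2$ case we normalize the linearizing parametrizations by $(\xi\circ\phi)'(0)=(\tilde\xi\circ\tilde\phi)'(0)=1$. Then $\alpha$ is increasing.

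\begin{lemma}\label{lem:dist}
As $z\to p$ with $\xi(z)\ne0$, we have
\begin{equation}\label{eq:crude}
\ln|\tilde\xi(h(z))|=(a+o(1))\ln|\xi(z)|.
\end{equation}
If $f$ and $g$ are $C^2$, then
\begin{equation}\label{eq:fine}
\tilde\xi(h(z))=(1+o(1))\,\alpha(\xi(z)).
\end{equation}
\end{lemma}

\begin{proof}
By the mean value theorem, the ratio of two defining functions of the same curve extends continuously to this curve. In particular, $\xi(f(z))/\xi(z)\to\mu$ as $z\to p$, and likewise for $g$.

Fix $\eps>0$. Take a box $V$ around $p$, in coordinates that straighten the local invariant manifolds, so small that the logarithms of these ratios differ from $\ln\mu$ and $\ln\tilde\mu$ by less than $\eps$ on $V$ and $h(V)$ respectively. Let $f^n(z)$ be the last iterate of $z$ before its orbit leaves $V$. This point lies in a fixed compact subset of $V$ on which neither $\xi$ nor $\tilde\xi\circ h$ vanishes. Therefore
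\[
\bigl|\ln|\xi(z)|+n\ln\mu\bigr|\le\eps n+C_\eps,\qquad
\bigl|\ln|\tilde\xi(h(z))|+n\ln\tilde\mu\bigr|\le\eps n+C_\eps .
\]
Since $n\to\infty$ as $z\to p$, this proves \eqref{eq:crude}.

In the $C^2$ case take linearizing coordinates $(X,Y)$ for $f$ and $(\tilde X,\tilde Y)$ for $g$, given by (H), with $X\circ\phi=\mathrm{id}$ and $\tilde X\circ\tilde\phi=\mathrm{id}$. Then $\xi/X\to1$ at $p$ and $\tilde\xi/\tilde X\to1$ at $\tilde p$. Let $V$ be a small box in the coordinates $(X,Y)$, and define $n$ as above. The point $f^n(z)$ is $o(1)$-close to $\phi(\mu^nX(z))$, and the latter lies in a fixed compact part of $W^u(p)\setminus\{p\}$. Hence
\[
\tilde X(h(z))=\tilde\mu^{-n}\tilde X\bigl(h(f^n(z))\bigr)=(1+o(1))\,\tilde\mu^{-n}\alpha(\mu^nX(z))=(1+o(1))\,\alpha(X(z)).
\]
Together with \eqref{eq:slow}, this gives \eqref{eq:fine}.
\end{proof}

\subsection{Smoothness along a transversal}

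\begin{lemma}\label{lem:trans}
Let $f,g$ be $C^2$. Let $\gamma$ be a $C^1$ arc that crosses $W^s(p)$ transversally at $\gamma(0)$, and suppose that $h\circ\gamma$ is also $C^1$.
\begin{itemize}
\item[1)] The spectral radius of $Dg(\tilde p)$ is at least $\mu$. Here $\tilde p$ is not assumed to be hyperbolic.
\item[2)] If $\tilde p$ is a saddle, then $\tilde\mu=\mu$ if and only if the vector $(h\circ\gamma)'(0)$ is transverse to $W^s(\tilde p)$. In this case $\alpha$ is linear.
\end{itemize}
\end{lemma}

\begin{proof}
Take linearizing coordinates $(X,Y)$ for $f$ and an arbitrarily small box $V=\{|X|,|Y|\le t_0\}$. After iterating, shortening and reparametrizing $\gamma$, we may assume that $\gamma\subset V$ and $X(\gamma(t))=t$. For $|t|\le t_0$ and large $n$, the first $n$ iterates of $\gamma(\mu^{-n}t)$ stay in $V$, and
\begin{equation}\label{eq:incl}
f^n(\gamma(\mu^{-n}t))\to\phi(t).
\end{equation}

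1) Let $\rho$ be greater than the spectral radius. Choose a norm in a chart at $\tilde p$, and then $V$, so that $\|Dg\|\le\rho$ on $h(V)$. The arc $h(\gamma[0,\mu^{-n}t_0])$ has length $O(\mu^{-n})$, so its $n$-th iterate has length $O(\rho^n\mu^{-n})$. The ends of this iterate tend to the distinct points $\tilde p$ and $h(\phi(t_0))$. Hence $\rho\ge\mu$.

2) Let $\tilde X$ be the linearizing coordinate for $g$, and put $F=\tilde X\circ h\circ\gamma$. This is a $C^1$ function with $F(0)=0$. By \eqref{eq:incl},
\[
\alpha(t)=\lim_{n\to\infty}\tilde\mu^nF(\mu^{-n}t)=\lim_{n\to\infty}(\tilde\mu/\mu)^n\bigl(F'(0)+o(1)\bigr)\,t .
\]
For $t\ne0$ this limit is finite and nonzero. If $F'(0)=0$, this forces $\tilde\mu>\mu$. If $F'(0)\neq0$, it forces $\tilde\mu=\mu$ and $\alpha(t)=F'(0)t$, first for small $t$ and then, by invariance, for all $t$.
\end{proof}

\section{Comparison of two saddles: proof of Lemma~\ref{lem:comp}}

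\subsection{The image of a contact}

Write $a=a(p)$, $b=b(q)$, $\alpha=\alpha_p$, $\beta=\beta_q$. Take an $N$-contact for each $N$. Passing to a subsequence and changing the signs of $\xi,\eta$, we may assume that $x=\xi\circ f^k$ and $y=\eta$. The objects $k,c,\delta,R,I,x$ depend on $N$, and all asymptotic notation in this section refers to $N\to\infty$.

Choose defining functions $\tilde\xi,\tilde\eta$ for $W^s_{\rm loc}(\tilde p)$, $W^u_{\rm loc}(\tilde q)$, with the signs as in Section~\ref{sec:local}, and put
\[
\tilde x=\tilde\xi\circ g^k,\qquad \tilde y=\tilde\eta,\qquad \tilde R=h(R).
\]
By (C0), $R$ shrinks to $q$ and $f^k(R)$ shrinks to $p$. So Lemma~\ref{lem:dist} and its time reversal apply uniformly on $R$. The functions $\tilde x\circ h$ and $\tilde y\circ h$ have the same signs as $x$ and $y$, and
\begin{equation}\label{eq:crudeR}
|\tilde x\circ h|=|x|^{a+o(1)},\qquad |\tilde y\circ h|=|y|^{b+o(1)}.
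\end{equation}
In the $C^2$ case, moreover,
\begin{equation}\label{eq:fineR}
\tilde x\circ h=(1+o(1))\,\alpha(x),\qquad \tilde y\circ h=(1+o(1))\,\beta(y).
\end{equation}

Fix a chart near $\tilde q$ whose second coordinate is $\tilde y$. Distances and gradients below are Euclidean in this chart, and \emph{vertical} means parallel to the $\tilde y$-axis. The first derivatives of $g^{k}$ and $g^{-k}$, and in the $C^2$ case the second ones, are bounded by $e^{Ck}$ with $C$ independent of $N$. By (C0), $e^{Ck}=\delta^{-o(1)}$ and $c=\delta^{o(1)}$. Thus on $\tilde R$ we have
\begin{equation}\label{eq:grad}
|\nabla\tilde x|=\delta^{o(1)},\qquad\text{and in the $C^2$ case}\quad \|\nabla^2\tilde x\|\le\delta^{-o(1)}.
\end{equation}

Fix $t>0$. By (C3), for large $N$ there is a point $z_t\in I$ with $y(z_t)=t\delta$. By (C2) and (C3), $x(z_t)=(1+o(1))\,ct\delta$. Put $w_t=h(z_t)$. Then
\begin{equation}\label{eq:wt}
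x_t:=\tilde x(w_t)=\delta^{a+o(1)},\qquad y_t:=\tilde y(w_t)=\delta^{b+o(1)}.
\end{equation}

\begin{proposition}\label{prop:trap}
Let $\sigma=\frac12\min(a,b)$. For large $N$ the disc of radius $\delta^\sigma$ centered at $w_t$ lies in $\tilde R$.
\end{proposition}

\begin{proof}
Otherwise the point $w\in\partial\tilde R$ nearest to $w_t$ is at a distance at most $\delta^\sigma$ from it. The segment $[w_t,w]$ lies in $\tilde R$. By \eqref{eq:grad} and \eqref{eq:wt}, both $|\tilde x(w)|$ and $|\tilde y(w)|$ are at most $\delta^{\sigma-o(1)}$. By \eqref{eq:crudeR}, at the point $h^{-1}(w)\in\partial R$ we have $\max(|x|,|y|)\le\delta^{\sigma'}$, with $\sigma'>0$ independent of $N$. For large $N$ this contradicts (C1).
\end{proof}

All segments considered below lie in this disc, so we may apply (C2) to their preimages.

\subsection{Comparison of the exponents}

Let $w$ be the vertical projection of $w_t$ to the line $\tilde y=0$. At $h^{-1}(w)$ we have $y=0$, so $x<\delta^N$ by (C2). Therefore
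\begin{equation}\label{eq:foot}
\tilde x(w)\le\delta^{aN/2}=o(x_t).
\end{equation}
On the other hand, $x_t-\tilde x(w)\le\delta^{-o(1)}y_t$ by \eqref{eq:grad}. Thus $\delta^{a+o(1)}\le\delta^{b-o(1)}$, that is, $a\ge b$. This proves statement 1).

From now on $f$ and $g$ are $C^2$. Move from $w_t$ by the distance $y_t/2$ in the direction of $\nabla\tilde x(w_t)$, and call the resulting point $w'$. By \eqref{eq:grad} and Taylor's formula,
\[
\tilde x(w')\ge x_t+\delta^{o(1)}y_t-\delta^{-o(1)}y_t^2\ge\delta^{b+o(1)}.
\]
Since $\tilde y(w')\in[y_t/2,\,3y_t/2]$, at $h^{-1}(w')$ we have $y=\delta^{1+o(1)}$. Then $x\le\delta^{1-o(1)}$ at this point by (C2), and so $\tilde x(w')\le\delta^{a-o(1)}$. Hence $b\ge a$, which proves statement 2).

\subsection{The power law}

Fix $0<t<t'$. By \eqref{eq:fineR} and \eqref{eq:slow},
\[
x_t=(1+o(1))\,\alpha(ct\delta),\qquad y_t=(1+o(1))\,\beta(t\delta).
\]
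Let $F(v)$ be the value of $\tilde x$ at the point with $\tilde y=v$ on the vertical line through $w_t$, and let $m=F'(y_t)$. For $v=O(y_t)$, Taylor's formula and the equality $a=b$ give
\[
F(v)=x_t+m(v-y_t)+O\bigl(\delta^{2a-o(1)}\bigr)=x_t+m(v-y_t)+o(x_t).
\]
Taking $v=0$ and using \eqref{eq:foot}, we get $m\ge(1-o(1))\,x_t/y_t$.

Now take $v=\beta(t'\delta)$. By \eqref{eq:P} and \eqref{eq:slow} for $\beta$, we have $v=O(y_t)$, and $v>y_t$ for large $N$. Therefore
\[
F(v)\ge(1-o(1))\,x_t\,v/y_t .
\]
At the preimage of the corresponding point, $y=(1+o(1))\,t'\delta$ by \eqref{eq:fineR} and \eqref{eq:slow}. So (C2) gives $x\le(1+o(1))\,ct'\delta$, and $F(v)\le(1+o(1))\,\alpha(ct'\delta)$. The two estimates of $F(v)$ yield
\begin{equation}\label{eq:mono}
\frac{\alpha(ct'\delta)}{\beta(t'\delta)}\ge(1-o(1))\,\frac{\alpha(ct\delta)}{\beta(t\delta)} .
\end{equation}

As in \eqref{eq:P}, write $\alpha(t)=t^aP(\ln t)$ and $\beta(t)=t^aQ(\ln t)$ for $t>0$. The functions $P$ and $Q$ have periods $T_1=2\ln|\mu_p|$ and $T_2=-2\ln|\lambda_q|$. Pass to a subsequence along which $\ln(c\delta)\to\tau_1 \pmod{T_1}$ and $\ln\delta\to\tau_2\pmod{T_2}$. By \eqref{eq:mono}, the function
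\[
G(\tau)=P(\tau_1+\tau)/Q(\tau_2+\tau)
\]
is nondecreasing on $\mathbb R$. By Dirichlet's theorem there are numbers $s_j\to+\infty$ that tend to $0$ modulo both periods. For $\tau<\tau'$ and large $j$ we have
\[
G(\tau)\le G(\tau')\le G(\tau+s_j)\to G(\tau).
\]
So $G$ is constant, and each of $P,Q$ has both periods $T_1$ and $T_2$. If $T_1/T_2$ is irrational, then $P$ and $Q$ are constant. This proves statement 3) and completes the proof of Lemma~\ref{lem:comp}.\qed

\section{The invariants}

\subsection{Outline of the proof}

\begin{definition}
A saddle $p_0$ is \emph{Liouvillian} if the following conditions hold.
\begin{itemize}
\item[(L1)] It has a transverse homoclinic point.
\item[(L2)] Every ordered pair $(q,p)$ of saddles related to $p_0$ is Liouvillian.
\item[(L3)] If such $p$ and $q$ lie on different orbits, then $\ln|\lambda_q|/\ln|\mu_p|$ is irrational.
\end{itemize}
\end{definition}

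We deduce the theorems from Lemma~\ref{lem:comp} and three further lemmas.

\begin{lemma}\label{lem:rigid}
Let $f,g$ be topologically conjugate $C^2$ diffeomorphisms, and let $p_0$ be a Liouvillian saddle of $f$. Then the conclusions of Theorem~\ref{thm:main} hold for all saddles related to $p_0$.
\end{lemma}

\begin{lemma}\label{lem:horse}
Let $f,g$ be topologically conjugate $C^2$ diffeomorphisms. If the conclusions of Theorem~\ref{thm:main} hold for all periodic points of a horseshoe $\Lambda$ of $f$, then the conclusions of Theorem~\ref{thm:horse} hold for $\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:generic}
For $1\le r\le\infty$ there is a residual set of maps in $\D^r$ for which every wild saddle is Liouvillian.
\end{lemma}

They are proved in Sections~\ref{sec:rigid}, \ref{sec:horse} and \ref{sec:generic}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:horse}]
Let $\mathcal R$ be the set from Lemma~\ref{lem:generic}. Theorem~\ref{thm:main} follows from Lemma~\ref{lem:rigid}. All periodic points of $\Lambda$ are related to $p$, so Lemma~\ref{lem:horse} gives Theorem~\ref{thm:horse}.
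\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Let $\mathcal R^1$ consist of the maps that satisfy (G) and the conclusion of Lemma~\ref{lem:generic}. The fixed point index over the double period is $-1$ for a saddle and $+1$ for an elliptic point. Hence a conjugacy $h$ preserves the types of periodic points. In particular, $g$ has an elliptic point and is not Anosov.

By (G) and Lemma~\ref{lem:generic}, all pairs of saddles are Liouvillian, both for $f$ and for $g$. Apply statement 1) of Lemma~\ref{lem:comp} to $h$ and to $h^{-1}$. For all saddles $p,q$ of $f$ we get $a(p)\ge b(q)$ and $a(p)^{-1}\ge b(q)^{-1}$. So all the numbers $a(p)$ and $b(q)$ are equal to one constant $\kappa$. The entropy formula in (G) now gives $h_{\rm top}(g)=\kappa\,h_{\rm top}(f)$. These entropies are equal, finite and positive, so $\kappa=1$. The signs of the multipliers are preserved as well.
\end{proof}

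\subsection{The multipliers of Liouvillian saddles are invariants}\label{sec:rigid}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
\emph{Step 1: two saddles with hyperbolic images.} By (L1), $p_0$ belongs to a horseshoe $\Lambda$. The set $h(\Lambda)$ is locally maximal for $g$ and carries an ergodic measure of positive entropy. By (K), it contains a horseshoe $\tilde\Lambda_0$ of $g$.

A local unstable manifold intersects $\tilde\Lambda_0$ in a Cantor set. Take a point of this set that is not one of its two extreme points. By the local product structure, every periodic point $\tilde p\in\tilde\Lambda_0$ close enough to it has points of $\tilde\Lambda_0$ on both branches of $W^u_{\rm loc}(\tilde p)$. The points of $W^s(\tilde p)$ are dense in $W^u_{\rm loc}(\tilde p)\cap\tilde\Lambda_0$. Thus \emph{both branches of $W^u(\tilde p)$ contain homoclinic points of $\tilde p$ that belong to $\tilde\Lambda_0$}.

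In the same way choose a periodic point $\tilde q\in\tilde\Lambda_0$, on another orbit, with such homoclinic points on both branches of $W^s(\tilde q)$. The points $p=h^{-1}(\tilde p)$ and $q=h^{-1}(\tilde q)$ lie in $\Lambda$, so they are saddles related to $p_0$.

\emph{Step 2: linearity on $W^u(p)$ and $W^s(q)$.} By (L2), (L3) and Lemma~\ref{lem:comp}, $h$ is a power function on one of the branches of $W^u(p)$. In particular, it is a $C^1$ diffeomorphism of this branch onto its image. By Step 1, this branch contains a homoclinic point $z\in\Lambda$ with $h(z)\in\tilde\Lambda_0$. Since $\Lambda$ and $\tilde\Lambda_0$ are hyperbolic, the intersections at $z$ and at $h(z)$ are both transverse.

Apply statement 2) of Lemma~\ref{lem:trans} to an arc of $W^u(p)$ through $z$. It shows that $a(p)=1$ and that $\alpha_p$ is linear on the whole line. Reversing the time, we find that $b(q)=1$ and that $\beta_q$ is linear.

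\emph{Step 3: an arbitrary saddle $p'$ related to $p_0$.} The curve $W^s(p')$ is crossed transversally by an arc of the unstable manifold of the orbit of $p$. By Step 2, $h$ is smooth on this arc. By statement 1) of Lemma~\ref{lem:trans}, the point $h(p')$ has a multiplier of modulus greater than $1$. Using $q$ and reversing the time, we see that it also has a multiplier of modulus less than $1$. So $h(p')$ is a saddle.

Now statement 2) of Lemma~\ref{lem:comp} applies to the pairs $(q,p')$ and $(p',p)$, and gives
\[
a(p')=b(q)=1,\qquad b(p')=a(p)=1 .
\]
Thus $p'$ and $h(p')$ have the same multipliers. Statement 2) of Lemma~\ref{lem:trans}, applied to the same arcs, shows that $\alpha_{p'}$ and $\beta_{p'}$ are linear.
\end{proof}

\subsection{The conjugacy is smooth on horseshoes}\label{sec:horse}

The main point of Lemma~\ref{lem:horse} is the hyperbolicity of $h(\Lambda)$. Steps 1 and 3 below adapt a method of controlling a H\"older cocycle through its periodic data, due to Kalinin \cite{Kal} and to DeWitt and Gogolev \cite{DG}. Here the H\"older continuity of $h$ is not given, and we prove it in Step 2. Step 4 follows the classical approach to smooth conjugacy of Anosov maps, see \cite{dlL}.

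\begin{proof}[Proof of Lemma~\ref{lem:horse}]
For $z\in\Lambda$ put
\[
u_n(z)=\ln\|Df^n|_{E^u_z}\|,\qquad A_n(z)=\|Dg^n(h(z))\|.
\]
The sequence $u_n$ is additive, and $u_n\ge\chi n-C$ for some $\chi>0$. The letter $C$ denotes various constants independent of $z$ and $n$. Each estimate below has a time-reversed counterpart.

\emph{Step 1: an upper bound for $Dg^n$.} For an invariant measure $\nu$ on $\Lambda$ let $\chi^+(\nu)=\inf_n\frac1n\int\ln A_n\,d\nu$. For ergodic $\nu$ this is the top exponent of $h_*\nu$. The function $\chi^+$ is upper semicontinuous. By assumption, it equals $\int u_1\,d\nu$ on periodic measures, and these measures are dense \cite{Si}. Hence $\chi^+(\nu)\ge\int u_1\,d\nu>0$ for every ergodic $\nu$. By time reversal, the other exponent of $h_*\nu$ is negative.

So (K) applies to $h_*\nu$. The orbits that it provides lie in $h(\Lambda)$, by local maximality. Passing to the limit along them, we get $\chi^+(\nu)=\int u_1\,d\nu$.

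By (S), applied to $\ln A_n-u_n$, for every $\eps>0$ there is $l$ such that $\ln A_l<u_l+\eps l$ on $\Lambda$. Using continuity and cutting orbits into pieces of length $l$, we find $C_\eps,\rho_\eps>0$ such that
\begin{equation}\label{eq:upper}
\|Dg^n(h(z'))\|\le C_\eps\,e^{u_n(z)+\eps n}
\end{equation}
whenever $z\in\Lambda$, $z'\in M$ and $d(f^j(z),f^j(z'))\le\rho_\eps$ for $0\le j\le n$.

\emph{Step 2: H\"older continuity.} Let $\theta<1$ be a contraction rate for the local invariant manifolds of $\Lambda$. Fix $\eps$ with $\theta_1:=e^\eps\theta<1$, a small size $\rho\le\rho_\eps$ of local manifolds, and a periodic orbit $O\subset\Lambda$. By assumption, $h$ is smooth along $W^u(O)$ and $W^s(O)$.

Let $z\in\Lambda$ and $f^{-m}(z)\in W^u_\rho(O)$. On $W^u_\rho(z)$ write $h=g^m\circ h\circ f^{-m}$. By bounded distortion, the derivative of $f^{-m}$ along this curve is at most $Ce^{-u_m(f^{-m}(z))}$. Together with \eqref{eq:upper}, this shows that
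\begin{equation}\label{eq:leaf}
\text{the derivative of $h$ along $W^u_\rho(z)$ is at most $Ce^{\eps m}$.}
\end{equation}

Call two points \emph{$(n,\sigma)$-close} if their $j$-th iterates are at a distance at most $\sigma$ for all $|j|\le n$. Fix $\sigma$ so small that any two $(n,3\sigma)$-close points $z,z'\in\Lambda$ are joined by an arc of $W^u_\rho(z)$ followed by an arc of $W^s_\rho(z')$, both of length at most $C\theta^n$.

By transitivity and shadowing, there is $n_1$ such that for all $n$ every $z\in\Lambda$ is $(n,\sigma)$-close to a point $z_n\in\Lambda$ with
\[
f^{-n-n_1}(z_n)\in W^u_\rho(O),\qquad f^{n+n_1}(z_n)\in W^s_\rho(O).
\]
By \eqref{eq:leaf} and its counterpart, $d(h(z_n),h(z_{n+1}))\le C\theta_1^n$. Since $z_n\to z$, summation gives $d(h(z),h(z_n))\le C\theta_1^n$. If $z$ and $z'$ are $(n,\sigma)$-close, then $z_n$ and $z'_n$ are $(n,3\sigma)$-close, and the same argument applies to this pair. Thus
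\begin{equation}\label{eq:holder}
d(h(z),h(z'))\le C\theta_1^n\quad\text{for $(n,\sigma)$-close } z,z'\in\Lambda .
\end{equation}

\emph{Step 3: hyperbolicity.} There is $L$ such that the function $w\mapsto\|Dg^n(w)\|$ is $L^n$-Lipschitz for every $n\ge1$. Fix an integer $K\ge1$ with $L\theta_1^K\le1$. By shadowing, every $z\in\Lambda$ is $(Kn,\sigma)$-close to a point $z'\in\Lambda$ with $f^m(z')=z'$ and $2Kn\le m\le2Kn+C$. By \eqref{eq:holder}, $|A_n(z)-A_n(z')|\le C$.

The multipliers of $z'$ and $h(z')$ coincide, so $A_m(z')\ge e^{u_m(z')}$. Apply \eqref{eq:upper} with $\eps'=\chi/(4K)$ in place of $\eps$:
\[
e^{u_m(z')}\le A_n(z')\,A_{m-n}(f^n(z'))\le A_n(z')\,C_{\eps'}\,e^{u_m(z')-u_n(z')+\eps'm}.
\]
Hence $A_n(z')\ge C^{-1}e^{\chi n/2}$, and $A_n(z)\ge C^{-1}e^{\chi n/2}-C$.

A similar bound holds for $g^{-1}$. So, uniformly on $h(\Lambda)$, the larger singular value of $Dg^n$ grows exponentially and the smaller one decays exponentially. By (D), $h(\Lambda)$ has a dominated splitting. The angle between its two lines is bounded from below, so the norms of $Dg^n$ on them are comparable to the singular values. Thus $h(\Lambda)$ is hyperbolic, and it is a horseshoe.

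\emph{Step 4: smoothness.} For $z\in\Lambda$ let $\phi_z\colon E^u_z\to W^u(z)$ be the nonstationary linearization \cite{KL}. This is a family of $C^2$ diffeomorphisms, continuous in $z$ in the $C^1$ topology on compact sets, such that
\[
\phi_z(0)=z,\qquad D\phi_z(0)=\mathrm{id},\qquad f\circ\phi_z=\phi_{f(z)}\circ Df .
\]
For $z,z'$ on the same unstable manifold, $\phi_{z'}^{-1}\circ\phi_z$ is affine. At a periodic point, $\phi_z$ is the linearizing parametrization. By Step 3, there is such a family $\tilde\phi$ for $h(\Lambda)$ as well.

Put $H_z=\tilde\phi_{h(z)}^{-1}\circ h\circ\phi_z$. For small vectors $v$ the value $H_z(v)$ is continuous in $(z,v)$. By assumption, $H_z$ is linear for $z$ in the dense set $W^u(O)\cap\Lambda$. Hence every $H_z$ is linear on a neighborhood of $0$ of uniform size. Since $H_{f(z)}\circ Df=Dg\circ H_z$, it is linear on the whole line. So $h$ is a $C^2$ diffeomorphism on each unstable manifold, and its derivative along $E^u$ is continuous on $\Lambda$. The same holds for the stable manifolds.

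These two derivatives define an invertible linear map $L_z\colon T_zM\to T_{h(z)}M$, continuous in $z\in\Lambda$. Nearby points $z,z'\in\Lambda$ are joined by an unstable and a stable arc of length $O(d(z,z'))$ that meet at a point of $\Lambda$. Therefore, in local charts,
\[
h(z')-h(z)=L_z(z'-z)+o(|z'-z|)
\]
uniformly on $\Lambda$. By Whitney's extension theorem, $h|_\Lambda$ has a $C^1$ extension with derivative $L_z$ on $\Lambda$. This extension is injective on the compact set $\Lambda$ and has invertible derivative there, so it is a diffeomorphism near $\Lambda$.
\end{proof}

\subsection{Wild saddles are generically Liouvillian}\label{sec:generic}

We first recall the standard way of transferring a tangency to related saddles.

\begin{proposition}\label{prop:tang}
Let a saddle $p_0$ of $f\in\D^r$ have a homoclinic tangency, and let $p,q$ be related to $p_0$. Then $f$ can be approximated in $\D^r$ by $C^\infty$ maps for which the unstable manifold of the orbit of $q$ has a quadratic tangency with the stable manifold of the orbit of $p$. It can also be approximated by maps for which $p_0$ has a transverse homoclinic point.
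\end{proposition}

\begin{proof}
Let $z$ be the point of tangency. The inclination lemma gives points $z^u_n\to z$ on the unstable manifold of the orbit of $q$, whose tangent lines converge to the common tangent line at $z$. If $q$ lies on the orbit of $p_0$, take $z^u_n=z$. Otherwise, as $n\to\infty$, the negative iterates of $z^u_n$ accumulate only on the negative iterates of $z$, on the orbits of $p_0$ and $q$, and on one heteroclinic orbit from $q$ to $p_0$. In both cases they stay away from $z$. Choose points $z^s_n\to z$ on the stable manifold of the orbit of $p$ in the same way.

There is a closed disc $B$ around $z$ that avoids the three periodic orbits and, for all large $n$, the negative iterates of $z_n^u$ and the positive iterates of $z^s_n$. For a fixed $n$ this configuration persists under small perturbations. So we may replace $f$ by a close $C^\infty$ map in $\D^r$; for area-preserving maps see \cite{Ze}.

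Let $\psi$ be a Hamiltonian diffeomorphism supported in $B$ that takes $z^u_n$ with its tangent line to $z^s_n$ with its tangent line. For large $n$ it can be chosen arbitrarily $C^r$-close to the identity. By a further small change of its second derivatives, we make the curvatures of the image of the unstable curve and of the stable curve different at $z^s_n$. When $f$ is replaced by $\psi\circ f$, the germ of the stable curve at $z^s_n$ is unchanged, and the germ of the unstable curve at $z^u_n$ is replaced by its image under $\psi$. This gives the quadratic tangency.

For the last statement, take $p=q=p_0$ and let $\psi$ carry $z_n^u$ to $z_n^s$ so that the two tangent lines become different.
\end{proof}

\begin{proposition}\label{prop:contact}
Suppose that for a $C^\infty$ map $f$ the unstable manifold of the orbit of $q$ has a quadratic tangency with the stable manifold of the orbit of $p$. Then, for any defining functions and any $N$, there is an $N$-contact from $q$ to $p$.
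\end{proposition}

\begin{proof}
Choose a point $z_0\in W^u_{\rm loc}(q)$ on the orbit of the tangency, and $k\ge1$ with $f^k(z_0)\in W^s_{\rm loc}(p)$. We take these two points in the domains of $\eta$ and $\xi$, at distances less than $1/N$ from $q$ and $p$. Take coordinates $(s,y)$ centered at $z_0$, with $y=\pm\eta$. Choose the sign in $x=\pm\xi\circ f^k$ so that $x(s,0)<0$ for small $s\ne0$. Then choose the sign of $y$ so that $c:=\partial_yx(0,0)>0$.

Let $R$ be a square centered at $z_0$, so small that the inclusions in (C0) hold and $|\partial_yx-c|<c/N$ on $R$. Let $I=R\cap\{s=0\}$. On $R$ we have
\[
|x(s,y)-x(s,0)-cy|\le\tfrac cN|y| .
\]
This gives the inequalities for $x$ in (C2) and (C3), for every $\delta>0$. The only common zero of $x$ and $y$ in $R$ is $z_0$. Hence all the remaining conditions hold when $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
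Call a \emph{marking} the following data:
\begin{itemize}
\item an open set $\mathcal U\subset\D^r$;
\item three related saddles $p_0,p,q$, possibly coinciding, that depend continuously on $f\in\mathcal U$;
\item defining functions $\xi,\eta$ of $W^s_{\rm loc}(p)$ and $W^u_{\rm loc}(q)$, given on fixed domains and continuous in $f$.
\end{itemize}
Every triple of related saddles of every map belongs to a marking: it suffices to write the local manifolds as graphs in fixed charts. Since $\D^r$ and $M$ are second countable, a countable collection of markings covers all such triples.

Fix a marking from this collection. For $N\ge1$ let $\mathcal O_N\subset\mathcal U$ be the set of maps with an $N$-contact from $q$ to $p$. Let $\mathcal O_0\subset\mathcal U$ be the set of maps for which $p_0$ has a transverse homoclinic point. All these sets are open. Indeed, with $k,c,\delta,R,I$ fixed, (C0)--(C3) are strict inequalities on compact sets, and transverse intersections persist. So the boundaries of the sets $\mathcal O_N$ are nowhere dense.

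If $p$ and $q$ lie on different orbits, then for each rational number the set of $f\in\mathcal U$ for which $\ln|\lambda_q|/\ln|\mu_p|$ equals this number is also nowhere dense. Indeed, it is closed in $\mathcal U$, and $\mu_p$ can be changed by a small perturbation in $\D^r$ supported away from the orbit of $q$.

Remove from $\D^r$ all these nowhere dense sets, for all markings of the collection. What remains is a residual set. Let $f$ belong to it, let $p_0$ be a wild saddle of $f$, and let $p,q$ be related to $p_0$. Take a marking that contains this triple. By Propositions~\ref{prop:tang} and~\ref{prop:contact}, $f$ lies in the closure of $\mathcal O_N$ for every $N\ge0$. It does not lie on the boundary, so $f\in\mathcal O_N$ for all $N$. This gives (L1) and (L2), and (L3) holds by construction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} F.~Abdenur and S.~Crovisier, ``Transitivity and topological mixing for $C^1$ diffeomorphisms,'' in \textit{Essays in Mathematics and its Applications}, Springer, 2012, pp.~1--16.

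\bibitem{ACW} A.~Avila, S.~Crovisier, and A.~Wilkinson, ``$C^1$ density of stable ergodicity,'' \textit{Advances in Mathematics}, vol.~379, 2021, 107496.

\bibitem{BG} J.~Bochi and N.~Gourmelon, ``Some characterizations of domination,'' \textit{Mathematische Zeitschrift}, vol.~263, 2009, pp.~221--231.

\bibitem{BC} C.~Bonatti and S.~Crovisier, ``R\'ecurrence et g\'en\'ericit\'e,'' \textit{Inventiones Mathematicae}, vol.~158, 2004, pp.~33--104.

\bibitem{BCF1} J.~Buzzi, S.~Crovisier, and T.~Fisher, ``The entropy of $C^1$-diffeomorphisms without a dominated splitting,'' \textit{Transactions of the AMS}, vol.~370, 2018, pp.~6685--6734.

\bibitem{BCF2} J.~Buzzi, S.~Crovisier, and T.~Fisher, ``Local perturbations of conservative $C^1$ diffeomorphisms,'' \textit{Nonlinearity}, vol.~30, 2017, pp.~3613--3636.

\bibitem{CT} T.~Catalan and A.~Tahzibi, ``A lower bound for topological entropy of generic non-Anosov symplectic diffeomorphisms,'' \textit{Ergodic Theory and Dynamical Systems}, vol.~34, 2014, pp.~1503--1524.

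\bibitem{DG} J.~DeWitt and A.~Gogolev, ``Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms,'' \textit{Geometric and Functional Analysis}, vol.~34, 2024; arXiv:2309.07323.

\bibitem{Du} P.~Duarte, ``Elliptic isles in families of area-preserving maps,'' \textit{Ergodic Theory and Dynamical Systems}, vol.~28, 2008, pp.~1781--1813.

\bibitem{GT} V.~Gelfreich and D.~Turaev, ``Universal dynamics in a neighborhood of a generic elliptic periodic point,'' \textit{Regular and Chaotic Dynamics}, vol.~15, 2010, pp.~159--164.

\bibitem{GST} S.~V.~Gonchenko, L.~P.~Shilnikov, and D.~V.~Turaev, ``On models with non-rough Poincar\'e homoclinic curves,'' \textit{Physica D}, vol.~62, 1993, pp.~1--14.

\bibitem{GPS} V.~Z.~Grines, O.~V.~Pochinka, and S.~van Strien, ``On 2-diffeomorphisms with one-dimensional basic sets and a finite number of moduli,'' \textit{Moscow Mathematical Journal}, vol.~16, 2016, pp.~727--749.

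\bibitem{Ha} P.~Hartman, ``On local homeomorphisms of Euclidean spaces,'' \textit{Bolet\'in de la Sociedad Matem\'atica Mexicana}, vol.~5, 1960, pp.~220--241.

\bibitem{IMS} Yu.~S.~Ilyashenko, S.~Minkov, and I.~Shilin, ``New numerical invariants of an unfolding of a polycycle `tears of the heart','' arXiv:2511.03062, 2025.

\bibitem{Kal} B.~Kalinin, ``Liv\v{s}ic theorem for matrix cocycles,'' \textit{Annals of Mathematics}, vol.~173, 2011, pp.~1025--1042.

\bibitem{Ka} A.~Katok, ``Lyapunov exponents, entropy and periodic orbits for diffeomorphisms,'' \textit{Publications Math\'ematiques de l'IH\'ES}, vol.~51, 1980, pp.~137--173.

\bibitem{KH} A.~Katok and B.~Hasselblatt, \textit{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A.~Katok and L.~Mendoza, Cambridge University Press, 1995.

\bibitem{KL} A.~Katok and J.~Lewis, ``Local rigidity for certain groups of toral automorphisms,'' \textit{Israel Journal of Mathematics}, vol.~75, 1991, pp.~203--241.

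\bibitem{dlL} R.~de la Llave, ``Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems,'' \textit{Communications in Mathematical Physics}, vol.~150, 1992, pp.~289--320.

\bibitem{dM} W.~de Melo, ``Moduli of stability of two-dimensional diffeomorphisms,'' \textit{Topology}, vol.~19, 1980, pp.~9--21.

\bibitem{dMvS} W.~de Melo and S.~van Strien, ``Diffeomorphisms on surfaces with a finite number of moduli,'' \textit{Ergodic Theory and Dynamical Systems}, vol.~7, 1987, pp.~415--462.

\bibitem{N77} S.~Newhouse, ``Quasi-elliptic periodic points in conservative dynamical systems,'' \textit{American Journal of Mathematics}, vol.~99, 1977, pp.~1061--1087.

\bibitem{N79} S.~Newhouse, ``The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms,'' \textit{Publications Math\'ematiques de l'IH\'ES}, vol.~50, 1979, pp.~101--151.

\bibitem{Pa} J.~Palis, ``A differentiable invariant of topological conjugacies and moduli of stability,'' \textit{Ast\'erisque}, vol.~51, 1978, pp.~335--346.

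\bibitem{Po} R.~A.~Posthumus, ``Homoclinic points and moduli,'' \textit{Ergodic Theory and Dynamical Systems}, vol.~9, 1989, pp.~389--398.

\bibitem{Ro} R.~C.~Robinson, ``Generic properties of conservative systems,'' \textit{American Journal of Mathematics}, vol.~92, 1970, pp.~562--603.

\bibitem{Sch} S.~J.~Schreiber, ``On growth rates of subadditive functions for semiflows,'' \textit{Journal of Differential Equations}, vol.~148, 1998, pp.~334--350.

\bibitem{Si} K.~Sigmund, ``Generic properties of invariant measures for Axiom A diffeomorphisms,'' \textit{Inventiones Mathematicae}, vol.~11, 1970, pp.~99--109.

\bibitem{Ze} E.~Zehnder, ``Note on smoothing symplectic and volume preserving diffeomorphisms,'' in \textit{Lecture Notes in Mathematics}, vol.~597, Springer, 1977, pp.~828--854.

\end{thebibliography}
\end{document}
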